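# Clans and finite generation in affine Springer theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma$ be a regular semisimple element of the loop Lie algebra of a reductive group $G$. Gorsky, Kivinen and Oblomkov assembled the homology of the affine Springer fibers of $\gamma,t\gamma,t^2\gamma,\dots$ into a quasi-coherent sheaf on a partial resolution of $T^*T^\vee/W$, and conjectured that this sheaf is coherent. We prove the conjecture for all $G$ and all $\gamma$. The proof uses, for arbitrary elements, a decomposition into clans resembling the one that Oblomkov and Yun used for homogeneous ones. For elliptic $\gamma$ we deduce that the Betti numbers of these fibers have a rational generating function. We also show that the sheaf depends only on a finite jet of $\gamma$.

## 1. Introduction

### 1.1. Affine Springer fibers and coherent sheaves

Affine Springer fibers were introduced by Kazhdan and Lusztig [KL]. They are best understood when the defining element $\gamma$ is homogeneous. The fiber is then paved by affine space bundles over smooth Hessenberg varieties [GKM], and it gives rise to modules over Cherednik algebras [VV], [OY].

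Oblomkov and Yun [OY, §5.5] derive their dimension formulas from the following observation. The pieces of the paving are indexed by alcoves. The Hessenberg variety of an alcove depends only on its *clan*, that is, on its position relative to finitely many hyperplanes. As the numerator of the slope grows, the clans dilate and the same finitely many varieties are repeated. For general $\gamma$ the torus action behind this picture is missing, and the pieces can be singular.

Gorsky, Kivinen and Oblomkov [GKO] found a structure that exists for every $\gamma$. Building on [BFN], [HKW] and [GK], they made the direct sum of the homology groups of the fibers of $t^k\gamma$, $k\geq0$, into a graded module over a commutative algebra $\mathcal A$. This module defines a quasi-coherent sheaf on $\operatorname{Proj}\mathcal A$, which for $\mathrm{GL}_n$ is the Hilbert scheme of $n$ points on $\mathbb C^\times\times\mathbb C$. Their *finite generation conjecture* states that the module is finitely generated when $\gamma$ is regular semisimple, so that the sheaf is coherent.

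To our knowledge, the conjecture has been verified only in families where the module can be computed. These include certain homogeneous elements of $\mathfrak{gl}_n$ [GKO] and the unramified elements of $\mathfrak{gl}_3$ [Tu]. Homogeneous elements of $\mathfrak{gl}_n$ of arbitrary slope are related to Hilbert schemes in [BHM]. For a single fiber, finite generation over the degree zero part of $\mathcal A$ can be deduced from a theorem of Yun [Y], whose proof is global. That statement does not compare different values of $k$.

In this paper we prove the conjecture in general. The argument is local, and it uses neither purity nor a paving.

### 1.2. Main results

Let $F=\mathbb C((t))$ and $\mathcal O=\mathbb C[[t]]$. Let $G$ be a connected reductive group over $\mathbb C$, and let $\mathrm{Gr}=G(F)/G(\mathcal O)$. We write $H_*$ for Borel–Moore homology with complex coefficients. For an ind-variety this means the direct limit over closed subvarieties of finite type.

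**1.2.1. The fibers.** For $\gamma\in\mathfrak g(F)$ put
$$\mathrm{Sp}_\gamma=\{gG(\mathcal O)\in \mathrm{Gr}:\ \mathrm{Ad}(g^{-1})\gamma\in\mathfrak g(\mathcal O)\}.$$
We take $\gamma\in\mathfrak g(\mathcal O)$, and we allow equivariance under a complex torus $A\subset G(\mathcal O)$ that fixes $\gamma$. The torus may be trivial, in which case it is dropped from the notation. Integrality is no restriction: one can discard the empty fibers and move an $A$-fixed point of the first nonempty one to the base point.

**1.2.2. The module.** The algebra $\mathcal A=\bigoplus_{d\ge0}\mathcal A_d$ is recalled in §3. It acts by convolution on
$$\mathbf M^A_\gamma=\bigoplus_{k\geq0}H^A_*(\mathrm{Sp}_{t^k\gamma}).$$
Let $\mathcal F^A_\gamma(k)$ be the sheaf on $\operatorname{Proj}\mathcal A$ attached to this module with its grading shifted by $k$. Put $\mathcal F^A_\gamma=\mathcal F^A_\gamma(0)$.

**Theorem 1.2.3.** *Let $\gamma$ be regular semisimple over $F$.*

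1. *The $\mathcal A$-module $\mathbf M^A_\gamma$ is finitely generated.*
2. *The sheaf $\mathcal F^A_\gamma$ is coherent. For $k\gg0$ we have $H^0(\mathcal F^A_\gamma(k))=H^A_*(\mathrm{Sp}_{t^k\gamma})$, and the higher cohomology of $\mathcal F^A_\gamma(k)$ vanishes.*

In the body of the paper, $(\mathfrak g,\gamma)$ is replaced by any representation of $G$ together with a *very stable* vector; see Theorem 6.1.1. This also covers Hilbert schemes of points on plane curve singularities (§8.2). Regularity cannot be dropped (§8.3). The proof gives no effective bound on the degrees of the generators.

Oblomkov and Yun showed that the total cohomology of an elliptic homogeneous fiber grows like the $r$-th power of the numerator of the slope, where $r$ is the rank. The next result is the analogue for all elliptic elements.

**Theorem 1.2.4.** *Let $G$ be semisimple of rank $r$, and let $\gamma$ be regular semisimple and elliptic.*

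1. *The series $\sum_{i,k}\dim H_i(\mathrm{Sp}_{t^k\gamma})\,q^iz^k$ is a rational function of $q$ and $z$.*
2. *For $k\gg0$, the dimension of $H_*(\mathrm{Sp}_{t^k\gamma})$ is a quasi-polynomial in $k$ of degree $r$. The support of $\mathcal F_\gamma$ has dimension $r$.*

**Theorem 1.2.5.** *For regular semisimple $\gamma$ there is an integer $N$ such that $\mathbf M_{\gamma'}\cong\mathbf M_\gamma$ as graded $\mathcal A$-modules whenever $\gamma'\equiv\gamma \bmod t^{N+1}$.*

The point of Theorem 1.2.5 is that one $N$ serves for all $k$. For $\mathrm{GL}_n$, Chen [C] showed that the underlying homology groups depend only on the root valuation datum. Theorems 1.2.4 and 1.2.5 are proved in §7.

**1.2.6. The method.** We cut the fiber of $t^k\gamma$ by the $G(\mathcal O)$-orbits $\mathrm{Gr}^\lambda$, and we divide the pairs $(\lambda,k)$ into clans. These resemble the clans of [OY], with each wall there corresponding to a slab of parallel walls, whose width depends only on $\gamma$. We show that moving deeper into a clan does not change the homology of a piece, and that this identification is the leading term of an operator in $\mathcal A$. The pieces need not be computed. A Noetherian argument handles the cancellation between them.

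Three ideas are borrowed. The term "clan" comes from [VV]. The use of leading terms along Schubert varieties is modelled on the proof that $\mathcal A$ itself is finitely generated [BFN, §6]. The transversality in §4.1 is a Lie algebra form of Harish-Chandra's submersion principle [HC].

### 1.3. Organization of the paper

The Algebra part defines the clans (§2) and recalls the convolution action (§3). The Geometry part constructs flows on jet groups (§4) and uses them to compare the pieces in a clan (§5). The Representations part proves the theorems (§§6–7) and ends with examples (§8).

# Part 1. Algebra

## 2. Coweights and clans

In this section we fix notation and define the order used to compare pieces.

### 2.1. The affine Grassmannian

Fix a maximal torus $T$ and a Borel subgroup containing it. Let $\Lambda^+$ be the set of dominant coweights, $\le$ the dominance order, and $2\rho$ the sum of the positive roots. For $\lambda\in\Lambda^+$, let $\mathrm{Gr}^\lambda=G(\mathcal O)/H_\lambda$ be the orbit of $t^\lambda$. A pair $(x,y)\in\mathrm{Gr}^2$ has *relative position* $\mu$ if it lies in the $G(F)$-orbit of $(t^0,t^\mu)$. We use the following standard facts (see [MV]).

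(a) The closure of $\mathrm{Gr}^\lambda$ is the union of the $\mathrm{Gr}^\nu$ with $\nu\le\lambda$. If $x\in\mathrm{Gr}^\lambda$ and $(x,y)$ has relative position $\mu$, then $y\in\overline{\mathrm{Gr}^{\lambda+\mu}}$.

(b) We have $H_{\lambda+\mu}\subset H_\lambda$, which gives a map $\pi:\mathrm{Gr}^{\lambda+\mu}\to\mathrm{Gr}^\lambda$. Among the pairs in (a), those with $y\in\mathrm{Gr}^{\lambda+\mu}$ are exactly the pairs $(\pi(y),y)$. They form an open subvariety isomorphic to $\mathrm{Gr}^{\lambda+\mu}$.

(c) If $\lambda$ and $\lambda+\mu$ are orthogonal to the same roots, then $\pi$ is a locally trivial fibration in affine spaces. Indeed, the two stabilizers then have the same image in $G$.

Choose a total order $\preceq$ on the coweight lattice that is compatible with addition and satisfies
$$\langle2\rho,\nu\rangle<\langle2\rho,\lambda\rangle\ \Longrightarrow\ \nu\prec\lambda.$$
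A lexicographic order will do. Let $\mathrm{Gr}^{\preceq\lambda}$ be the union of the orbits $\mathrm{Gr}^\nu$ with $\nu\preceq\lambda$ that lie in the same connected component as $t^\lambda$. This is a finite union. It is a projective variety in which $\mathrm{Gr}^\lambda$ is open.

**Lemma 2.1.1.** *Let $x\in\mathrm{Gr}^{\preceq\lambda}$, and let $(x,y)$ have relative position $\le\mu$. Then $y\in\mathrm{Gr}^{\preceq\lambda+\mu}$. If $y\in\mathrm{Gr}^{\lambda+\mu}$, then the relative position is $\mu$ and $x=\pi(y)$.*

*Proof.* Let $x\in\mathrm{Gr}^{\lambda_1}$ and $y\in\mathrm{Gr}^\nu$, with relative position $\mu_1$. By (a), $\nu\preceq\lambda_1+\mu_1\preceq\lambda+\mu$, and all three lie in the same component. If $\nu=\lambda+\mu$, then $\lambda_1=\lambda$ and $\mu_1=\mu$, so (b) applies. ∎

### 2.2. Clans

Let $V$ be a finite-dimensional representation of $G$. Fix a basis $e_i$ of weight vectors, with weights $\chi_i$. For $x=gG(\mathcal O)$ define the lattice
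$$L_k(x)=t^{-k}gV(\mathcal O).$$
Put $\mathcal P=\Lambda^+\times\mathbb Z_{\ge0}$. For $p=(\lambda,k)\in\mathcal P$ we have
$$L_k(t^\lambda)=\bigoplus_i t^{n_i(p)}\mathcal O e_i,\qquad n_i(p)=\chi_i(\lambda)-k.$$

Fix an integer $N\ge0$; it will be specified in §4.2. The *wall functions* on $\mathcal P$ are:

- the function $k$;
- $\alpha(\lambda)$, for the simple roots $\alpha$;
- $\omega(\lambda)$, for $\omega$ in a fixed basis of the character group of $G$;
- $n_i(p)-j$, for all $i$ and all $0\le j\le N$.

**Definition 2.2.1.** A *clan* is a nonempty subset of $\mathcal P$ obtained by prescribing the sign ($-$, $0$ or $+$) of every wall function. We write $p\trianglelefteq p'$ if $p$ and $p'$ lie in the same clan and $|f(p)|\le|f(p')|$ for every wall function $f$.

This is a partial order, because the wall functions separate points.

**Lemma 2.2.2.**

1. *Let $p=(\lambda,k)\trianglelefteq p'=(\lambda',k')$. Then $p'-p\in\mathcal P$, and $\lambda,\lambda'$ are orthogonal to the same roots. Writing $n_i=n_i(p)$ and $n_i'=n_i(p')$, for each $i$ one of the following holds:*
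$$n_i'\le n_i<0,\qquad 0\le n_i=n_i'\le N,\qquad N<n_i\le n_i'.$$
2. *Every infinite subset of $\mathcal P$ contains an infinite strictly increasing sequence.*

*Proof.* Part (1) is read off from the signs and absolute values of the wall functions. For (2), note that there are finitely many clans. The map $p\mapsto(|f(p)|)_f$ embeds each clan, as an ordered set, in some $\mathbb Z_{\ge0}^l$. Now apply Dickson's lemma. ∎

## 3. The convolution algebra

In this section we recall the algebra and its action, written in terms of bivariant classes.

### 3.1. The algebra

For $d\geq0$ let
$$R_d=\{(y,w)\in\mathrm{Gr}\times V(\mathcal O):\ w\in L_d(y)\}.$$
Let $Z\subset\mathrm{Gr}$ be a closed finite union of orbits. For $m\gg0$, the part of $R_d$ over $Z$ is the preimage of a closed subvariety of $Z\times V(\mathcal O/t^m)$ that is stable under $G(\mathcal O/t^m)$. Let $\mathfrak R_{d,Z}$ be the quotient stack of this subvariety. It is proper over the smooth stack
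$$\mathfrak V=[V(\mathcal O/t^m)/G(\mathcal O/t^m)].$$
Up to a shift of degree, $H_*(\mathfrak R_{d,Z})$ is independent of $m$. One defines $\mathcal A_d=\varinjlim_ZH_*(\mathfrak R_{d,Z})$.

Convolution makes $\mathcal A=\bigoplus_{d\ge0}\mathcal A_d$ a **commutative, finitely generated** $\mathbb C$-algebra. Indeed, the Coulomb branch algebra of $(G\times\mathbb G_m,V)$ has these two properties [BFN, Propositions 5.15 and 6.8]. It is graded by $\pi_1(\mathbb G_m)=\mathbb Z$, and $\mathcal A$ is its nonnegative part modulo the equivariant parameter of $\mathbb G_m$. For $V=\mathfrak g$ this is the algebra of [GKO].

### 3.2. The action

Fix $v\in V(\mathcal O)$ and a torus $A\subset G(\mathcal O)$ fixing $v$. Put
$$\mathrm{Sp}_k=\{x\in\mathrm{Gr}:v\in L_k(x)\},\qquad \mathbf M^A_v=\bigoplus_{k\ge0}H^A_*(\mathrm{Sp}_k).$$
Let $X\subset\mathrm{Sp}_k$ be an $A$-stable locally closed subvariety of finite type. The rule $gG(\mathcal O)\mapsto t^kg^{-1}v$ defines an $A$-invariant map $X\to\mathfrak V$, and
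$$C(X):=X\times_{\mathfrak V}\mathfrak R_{d,Z}=\{(x,y)\in X\times\mathrm{Sp}_{k+d}:\ \text{the relative position of }(x,y)\text{ occurs in }Z\}.$$

Since $\mathfrak V$ is smooth, a class $a\in H_*(\mathfrak R_{d,Z})$ is the same as a bivariant class for $\mathfrak R_{d,Z}\to\mathfrak V$ [FM]. It therefore defines an $H^*_A$-linear map
$$a^!:H^A_*(X)\to H^A_*(C(X)).$$
These maps commute with proper push-forward in $X$, and with restriction to open subsets of $X$ and of $\mathfrak R_{d,Z}$.

When $X$ is closed, the second projection $\mathrm{pr}_2:C(X)\to\mathrm{Sp}_{k+d}$ is proper, and one sets
$$a\cdot\xi=\mathrm{pr}_{2*}\,a^!\xi.$$
This is the convolution of [HKW], [GK] and [GKO], where it is shown to make $\mathbf M^A_v$ a graded $\mathcal A$-module.

### 3.3. Monopole classes

For a section $\sigma$ of a vector bundle on a variety $Y$, with zero set $Y'$, let $\sigma^!:H_*(Y)\to H_*(Y')$ be the cap product with the pull-back of the Thom class.

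Let $(\mu,d)\in\mathcal P$ and $Z=\overline{\mathrm{Gr}^\mu}$. The open part $\mathfrak R^\mu\subset\mathfrak R_{d,Z}$ lying over $\mathrm{Gr}^\mu$ is smooth and irreducible. It is the zero locus of the tautological section of the bundle with fiber $V(\mathcal O)/(V(\mathcal O)\cap L_d(y))$, and this section is transversal. Let $r_{\mu,d}\in\mathcal A_d$ be the class of the closure of $\mathfrak R^\mu$.

For $X$ as in §3.2, let $X^\mu$ be the variety of pairs $(x,y)\in X\times\mathrm{Gr}$ of relative position $\mu$. The projection $\mathrm{pr}_1:X^\mu\to X$ is smooth. On $X^\mu$ there is a vector bundle with fiber
$$L_k(x)/\big(L_k(x)\cap L_{k+d}(y)\big).\tag{3.1}$$
The vector $v$ gives a section $\sigma$ of this bundle, whose zero set is $C(X)\cap X^\mu$.

**Lemma 3.3.1.** *For $\xi\in H^A_*(X)$, the restriction of $r_{\mu,d}^!\xi$ to the open subset $C(X)\cap X^\mu$ is $\sigma^!\mathrm{pr}_1^*\xi$.*

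*Proof.* Both operations come from bivariant classes for $\mathfrak R^\mu\to\mathfrak V$. As $\mathfrak V$ is smooth, such a class is determined by its value on $[\mathfrak V]$. Both values equal $[\mathfrak R^\mu]$: the first by definition, and the second by transversality. ∎

# Part 2. Geometry

## 4. Very stable vectors

In this section we construct the flows that replace the torus action of the homogeneous case.

### 4.1. Transversality

**Definition 4.1.1.** The vector $v$ is *very stable* if no nonzero element of the null cone of $V^*(\overline F)$ vanishes on $\mathfrak g(\overline F)\cdot v$.

A regular semisimple $\gamma\in\mathfrak g(\mathcal O)$ is very stable. Indeed, under an invariant form the annihilator of $[\mathfrak g,\gamma]$ is the centralizer of $\gamma$. This is a Cartan subalgebra, so it contains no nonzero nilpotent element.

From now on $v$ is very stable. Let $\Phi_i\in\mathcal O[G]$ be the function whose value at $h$ is the $i$-th coordinate of $h^{-1}v$. For a coweight $\lambda$ put
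$$I_\lambda=\{i:\chi_i(\lambda)>0\}.$$

**Lemma 4.1.2.** *For $I=I_\lambda$, the morphism $(\Phi_i)_{i\in I}:G_F\to\mathbb A^I_F$ is smooth.*

*Proof.* Suppose its differential is not surjective at $h\in G(\overline F)$. Then a nonzero linear combination $\eta$ of the $e_i^*$, $i\in I$, vanishes on $\mathfrak g\cdot h^{-1}v$. All $\lambda$-weights of $\eta$ are negative, so $\eta$ lies in the null cone. Then $h\eta$ contradicts Definition 4.1.1. ∎

### 4.2. Flows on jet groups

Since $G_F$ is affine, Lemma 4.1.2 provides vector fields $\partial_i$ on $G_F$, for $i\in I$, such that
$$\partial_i\Phi_j=\delta_{ij}\qquad(i,j\in I).$$
They need not commute. Only finitely many sets $I=I_\lambda$ occur, and we fix such fields for each of them.

**We choose $N$ so that every $t^N\partial_i$ preserves $\mathcal O[G]$.** This is the integer used to define the clans. It is independent of $\lambda$ and $k$.

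**Lemma 4.2.1.** *Let $I=I_\lambda$, $i\in I$ and $m\geq1$. There are automorphisms $\phi_i(u)$ of the complex variety $G(\mathcal O/t^m)$, depending algebraically on $u\in t^{N+1}\mathcal O$, such that $\phi_i(u)^{-1}=\phi_i(-u)$ and*
$$\Phi_j(\phi_i(u)h)=\Phi_j(h)+\delta_{ij}u\pmod{t^m}\qquad(j\in I).$$

*Proof.* The derivation $u\partial_i$ maps $\mathcal O[G]$ into $t\mathcal O[G]$. Hence $\exp(u\partial_i)$ is a finite sum on $\mathcal O[G]/t^m$. It is an automorphism of this $\mathcal O/t^m$-algebra, and it is polynomial in finitely many coefficients of $u$. Let $\phi_i(u)$ be the induced map on $\mathcal O/t^m$-points. The formula follows from $\partial_i\Phi_j=\delta_{ij}$ and $\partial_i^2\Phi_j=0$. ∎

## 5. Schubert pieces of affine Springer fibers

In this section we compare the pieces attached to two comparable points of a clan.

### 5.1. The pieces

For $p=(\lambda,k)\in\mathcal P$ put
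$$\mathrm{Sp}(p)=\mathrm{Sp}_k\cap\mathrm{Gr}^\lambda,\qquad\mathrm{Sp}(\preceq p)=\mathrm{Sp}_k\cap\mathrm{Gr}^{\preceq\lambda}.$$
Explicitly,
$$\mathrm{Sp}(p)=\{h\in G(\mathcal O):\ \operatorname{val}\Phi_i(h)\ge n_i(p)\text{ for all }i\}/H_\lambda.\tag{5.1}$$
A condition with $n_i(p)\le0$ is vacuous, because $v\in V(\mathcal O)$. Since $k\ge0$, only the indices $i\in I_\lambda$ matter.

The flows of §4.2 need not commute with $H_\lambda$ or with $A$. The following lemma lets us ignore this.

**Lemma 5.1.1.** *Let a linear algebraic group $J$ act on a variety $Y$. Let $\sigma$ be an invariant section of an equivariant vector bundle, with zero set $Y'$. If $\sigma^!:H_*(Y)\to H_*(Y')$ is bijective, then so is $\sigma^!:H^J_*(Y)\to H^J_*(Y')$.*

*Proof.* Let $e$ be the rank of the bundle. The Thom class gives a morphism of equivariant complexes $\omega_Y\to i_*\omega_{Y'}[2e]$. Its push-forward to a point is a morphism in $D^b_J(\mathrm{pt})$ that becomes invertible after forgetting $J$. The forgetful functor is conservative. ∎

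### 5.2. Translation inside a clan

**Proposition 5.2.1.** *Let $p\trianglelefteq p'$ and $p'-p=(\mu,d)$. There is a commutative square of $H_A^*$-linear maps*
$$\begin{array}{ccc}
H^A_*(\mathrm{Sp}(\preceq p))&\xrightarrow{\ \tilde\theta\ }&H^A_*(\mathrm{Sp}(\preceq p'))\\
\downarrow&&\downarrow\\
H^A_*(\mathrm{Sp}(p))&\xrightarrow{\ \theta\ }&H^A_*(\mathrm{Sp}(p'))
\end{array}$$
*in which the vertical maps are restrictions, $\theta$ is an isomorphism, and $\tilde\theta$ is compatible with the action of $r_{\mu,d}$ on $\mathbf M^A_v$.*

*Proof.* Write $p=(\lambda,k)$ and $p'=(\lambda',k')$, and use the notation $n_i,n_i'$ of Lemma 2.2.2. Let $\pi:\mathrm{Gr}^{\lambda'}\to\mathrm{Gr}^\lambda$ be the projection, and put
$$Y=\pi^{-1}(\mathrm{Sp}(p)),\qquad Y'=\mathrm{Sp}(p').$$
By Lemma 2.2.2(1), the conditions (5.1) for $p'$ imply those for $p$. Hence $Y'\subset Y$.

*Step 1: the square.* By §2.1(b), $Y$ is an open subvariety of $\mathrm{Sp}(p)^\mu$. The section $\sigma$ of the bundle (3.1) restricts to $Y$, where its zero set is $Y'$. Define $\theta=\sigma^!\pi^*$.

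Let $C=C(\mathrm{Sp}(\preceq p))$, formed with $Z=\overline{\mathrm{Gr}^\mu}$. By Lemma 2.1.1, $\mathrm{pr}_2$ maps $C$ to $\mathrm{Sp}(\preceq p')$. Define $\tilde\theta=\mathrm{pr}_{2*}r^!_{\mu,d}$. By §3.2 it is compatible with the action of $r_{\mu,d}$.

By Lemma 2.1.1 again, the open subset $\mathrm{pr}_2^{-1}(Y')\subset C$ consists of the pairs $(\pi(y),y)$ with $y\in Y'$. So $\mathrm{pr}_2$ identifies it with $Y'$. Proper push-forward commutes with open restriction, and therefore Lemma 3.3.1 shows that the square commutes.

*Step 2: $\theta$ is bijective.* The map $\pi^*$ is bijective by §2.1(c) and Lemma 2.2.2(1). It remains to treat $\sigma^!$.

Take $m$ large, and let $H$ be the image of $H_{\lambda'}$ in $G(\mathcal O/t^m)$. Then $Y=\tilde Y/H$ and $Y'=\tilde Y'/H$, where
$$\tilde Y=\{h:\operatorname{val}\Phi_i(h)\ge n_i,\ i\in I_\lambda\},\qquad\tilde Y'=\{h:\operatorname{val}\Phi_i(h)\ge n_i',\ i\in I_\lambda\}$$
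are subvarieties of $G(\mathcal O/t^m)$. The indices outside $I_\lambda$ can be omitted in both, since for them $n_i'\le n_i\le0$.

Let $S=\{i:n_i'>n_i\}$. By Lemma 2.2.2(1), every $i\in S$ has $n_i>N$, and in particular $S\subset I_\lambda$. For $i\notin S$, the conditions defining $\tilde Y$ and $\tilde Y'$ agree. The pull-back of the bundle (3.1) to $\tilde Y$ is the trivial bundle with fiber
$$E=\bigoplus_{i\in S}t^{n_i}\mathcal O/t^{n_i'}\mathcal O,$$
and the section is $\sigma(h)=(\Phi_i(h))_{i\in S}$.

Represent the $i$-th summand of $E$ by the span of the $t^j$ with $n_i\le j<n_i'$. This span lies in $t^{N+1}\mathcal O$. Writing $S=\{i_1,\dots,i_l\}$, we may therefore use Lemma 4.2.1 to define
$$\tilde Y'\times E\longrightarrow\tilde Y,\qquad (h,u)\longmapsto\phi_{i_1}(u_{i_1})\cdots\phi_{i_l}(u_{i_l})\,h.$$
The composite of this map with $\sigma$ is the projection to $E$. The map is an isomorphism: its inverse reads off $u=\sigma(h)$ and undoes the flows in reverse order.

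Thus $\sigma^!:H_*(\tilde Y)\to H_*(\tilde Y')$ is the Thom isomorphism of a trivial bundle. Lemma 5.1.1 with $J=A\times H$ completes the proof. ∎

# Part 3. Representations

## 6. Finite generation

In this section we prove the general theorem and deduce Theorem 1.2.3.

### 6.1. The general statement

**Theorem 6.1.1.** *Let $V$ be a representation of $G$, let $v\in V(\mathcal O)$ be very stable, and let $A\subset G(\mathcal O)$ be a torus fixing $v$. Then $\mathbf M^A_v$ is a finitely generated $\mathcal A$-module.*

*Proof.* For $p\in\mathcal P$ let
$$K(p)=\operatorname{im}\big(H^A_*(\mathrm{Sp}(\preceq p))\to H^A_*(\mathrm{Sp}(p))\big).$$
If $p\trianglelefteq p'$, then $\theta(K(p))\subset K(p')$ by Proposition 5.2.1. Call $p'$ *new* if this inclusion is strict for every $p\trianglelefteq p'$ with $p\ne p'$.

*Step 1: there are finitely many new elements.* Otherwise, Lemma 2.2.2(2) gives a strictly increasing sequence $p_1,p_2,\dots$ of new elements. Use the isomorphisms $\theta$ between consecutive terms to identify every $H^A_*(\mathrm{Sp}(p_j))$ with $H^A_*(\mathrm{Sp}(p_1))$. The $K(p_j)$ then form a strictly increasing chain of submodules of a finitely generated $H^*_A$-module. This is impossible.

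*Step 2: the new elements generate.* Let $M(p)$ be the image of $H^A_*(\mathrm{Sp}(\preceq p))$ in $\mathbf M^A_v$. These subspaces span $\mathbf M^A_v$. Let $\mathbf M'$ be the $\mathcal A\otimes H^*_A$-submodule generated by the $M(p)$ with $p$ new. By Step 1 it is finitely generated.

We prove that $M(p')\subset\mathbf M'$ for all $p'=(\lambda',k')$. We use induction first on $k'+\sum_\omega|\omega(\lambda')|$, and then on $\lambda'$ with respect to $\preceq$. This is well founded, because only finitely many dominant coweights satisfy given bounds on the $|\omega|$ and on $2\rho$.

We may assume that $p'$ is not new. Choose $p\trianglelefteq p'$ with $p\ne p'$ and $\theta(K(p))=K(p')$, and write $p'-p=(\mu,d)$. Then $p$ comes earlier in the induction. Indeed, if the first quantity is the same for $p$ and $p'$, then $d=0$ and all $\omega(\mu)$ vanish, so $\langle2\rho,\mu\rangle>0$.

Given $\xi'\in H^A_*(\mathrm{Sp}(\preceq p'))$, choose $\xi\in H^A_*(\mathrm{Sp}(\preceq p))$ such that $\xi'-\tilde\theta\xi$ restricts to zero on $\mathrm{Sp}(p')$. By the long exact sequence in homology, this difference comes from the closed complement of $\mathrm{Sp}(p')$. That complement is either empty or of the form $\mathrm{Sp}(\preceq p'')$, where $p''=(\lambda'',k')$ and $\lambda''\prec\lambda'$ lies in the same component. Thus the image of $\xi'$ lies in
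$$r_{\mu,d}\,M(p)+M(p'').$$
By induction this is contained in $\mathbf M'$.

*Step 3: removing $H_A^*$.* The classes supported over the base point of $\mathrm{Gr}$ form a subalgebra $H^*_G\subset\mathcal A_0$. It acts through the characteristic classes of the torsor $G(F)\to\mathrm{Gr}$. In $H^*_{G(\mathcal O)}(\mathrm{Gr})$ these classes agree with the ones pulled back from a point, as one sees by restricting to the $T$-fixed points. So $H_G^*$ acts on $\mathbf M^A_v$ through $H^*_G\to H^*_A$.

The torus $A$ maps injectively to $G$, so $H_A^*$ is finite over $H^*_G$. Finite generation over $\mathcal A\otimes H_A^*$ therefore implies finite generation over $\mathcal A$. ∎

### 6.2. Proof of Theorem 1.2.3

Part (1) is Theorem 6.1.1 for $V=\mathfrak g$ and $v=\gamma$, which is very stable by §4.1.

Since $\mathcal A$ is Noetherian, a finitely generated graded module defines a coherent sheaf on $\operatorname{Proj}\mathcal A$. The local cohomology of such a module, with support in $\mathcal A_{>0}$, vanishes in large degrees. The standard comparison between local cohomology and sheaf cohomology gives the rest of (2). ∎

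## 7. Growth and local constancy

In this section the torus $A$ is trivial.

### 7.1. Bounded clans

The following lemma is the counterpart of the fact that only bounded clans contribute in the elliptic case [OY, §5.5]. Fix a norm on the space of coweights.

**Lemma 7.1.1.** *Suppose that every $\mathrm{Sp}_k$ is of finite type. Then there is a constant $c$ such that $|\lambda|\le c(k+1)$ whenever $\mathrm{Sp}(\lambda,k)\ne\emptyset$.*

*Proof.* Otherwise there are $p_j=(\lambda_j,k_j)$ in a single clan, with nonempty pieces, such that $|\lambda_j|/(k_j+1)\to\infty$. Let $\Sigma$ be the cone of real vectors $(\mu,d)$ on which the linear part of each wall function is $\le0$, $=0$ or $\ge0$, according to the sign of that function on the clan.

A limit point of $p_j/|\lambda_j|$ is a nonzero vector of $\Sigma$ with $d=0$. The cone $\Sigma\cap\{d=0\}$ is rational, so it contains a nonzero integral vector $(\mu,0)$. Then $p_1\trianglelefteq p_1+(j\mu,0)$ for all $j\ge0$.

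A variety is nonempty if and only if its Borel–Moore homology is nonzero. By Proposition 5.2.1, $\mathrm{Sp}_{k_1}$ therefore meets infinitely many orbits. This contradicts the hypothesis. ∎

### 7.2. Proof of Theorem 1.2.4

For elliptic $\gamma$, each $\mathrm{Sp}_k$ is a projective variety [KL], so $H_*(\mathrm{Sp}_k)$ is finite-dimensional.

Let $\overline{\mathcal A}$ be the image of $\mathcal A$ in $\operatorname{End}(\mathbf M_\gamma)$. It is commutative and finitely generated. It is bigraded by $d$ and by the shift of homological degree. Its part with $d=0$ is finite-dimensional, because it acts faithfully on the sum of the finitely many $H_*(\mathrm{Sp}_k)$ that contain generators.

The Hilbert–Serre theorem now shows that the series in (1) is a polynomial divided by a product of factors $1-q^{a}z^{d}$ with $d>0$. It also shows that $\dim H_*(\mathrm{Sp}_k)$ is a quasi-polynomial for $k\gg0$, whose degree is the dimension of the support of $\mathcal F_\gamma$. It remains to find this degree.

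By Lemma 2.2.2(2), $\mathcal P$ has finitely many minimal elements for $\trianglelefteq$, and every element lies above one of them. By Proposition 5.2.1, the numbers $\dim H_*(\mathrm{Sp}(p))$ are therefore bounded. Lemma 7.1.1 and the long exact sequences give
$$\dim H_*(\mathrm{Sp}_k)=O(k^r).$$

Conversely, by (5.1), $\mathrm{Sp}_k$ contains the union of all $\mathrm{Gr}^\lambda$ such that $\alpha(\lambda)\le k$ for every root $\alpha$. This is a closed union of Schubert cells, and the number of cells is at least a positive constant times $k^r$. Its homology injects into $H_*(\mathrm{Gr})$, and hence into $H_*(\mathrm{Sp}_k)$. So the degree is $r$. ∎

### 7.3. Proof of Theorem 1.2.5

We prove the statement for any very stable $v$, with $N$ as in §4.2. Let $v'\equiv v\bmod t^{N+1}$, and put $v_s=v+s(v'-v)$ for $s\in\mathbb A^1$. The coordinates of $h^{-1}v_s$ are
$$\Phi_i^s=\Phi_i+s\Psi_i,\qquad\Psi_i\in t^{N+1}\mathcal O[G].$$
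Let $\mathcal S_k\subset\mathrm{Gr}\times\mathbb A^1$ be the family of the varieties $\mathrm{Sp}_k$ attached to the $v_s$.

The construction of §3.2 applies to this family. Gysin restriction to a fiber $s=s_0$ is a bivariant operation of even degree, so it commutes with the operations $a^!$ and with proper push-forward. It therefore gives a map of $\mathcal A$-modules
$$\bigoplus_kH_*(\mathcal S_k)\to\mathbf M_{v_{s_0}}.$$
We show that this map is bijective for every $s_0$. Taking $s_0=0$ and $s_0=1$ then proves the theorem.

By the five lemma, it suffices to treat the part over one orbit $\mathrm{Gr}^\lambda$. By Lemma 5.1.1, it then suffices to show that for large $m$ the variety
$$\{(h,s)\in G(\mathcal O/t^m)\times\mathbb A^1:\ \operatorname{val}\Phi_i^s(h)\ge n_i(\lambda,k),\ i\in I_\lambda\}\tag{7.1}$$
is a trivial family over $\mathbb A^1$.

For $i,j\in I_\lambda$ we have $\partial_j\Psi_i\in t\mathcal O[G]$. So the matrix $(\delta_{ij}+s\,\partial_j\Psi_i)$ is invertible over the $t$-adic completion of $\mathcal O[G][s]$. Solve
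$$\sum_jc_j(\delta_{ij}+s\,\partial_j\Psi_i)=\Psi_i\qquad(i\in I_\lambda).$$
The solutions $c_j$ are divisible by $t^{N+1}$. Hence
$$D=\partial/\partial s-\sum_jc_j\partial_j$$
is a derivation of $(\mathcal O[G]/t^m)[s]$. It satisfies $Ds=1$, and $D\Phi_i^s=0$ for $i\in I_\lambda$.

On each graded piece of the $t$-adic filtration, $D$ acts as $\partial/\partial s$. So $D$ is locally nilpotent. Its exponential is an action of $\mathbb G_a$ on (7.1) that covers translation on $\mathbb A^1$. This action trivializes the family. ∎

## 8. Examples

### 8.1. Type $A_1$

Let $G=\mathrm{SL}_2$ and $\gamma=\begin{pmatrix}0&1\\t&0\end{pmatrix}$. For $h=\begin{pmatrix}a&b\\c&e\end{pmatrix}$, the coordinate of $h^{-1}\gamma h$ along the positive root is
$$\Phi=e^2-tb^2.$$
The vector fields $\partial/\partial b$ and $\partial/\partial e$ lift to $\mathrm{SL}_2$. The field $\partial=\frac12(a\,\partial/\partial e+t^{-1}c\,\partial/\partial b)$ satisfies $\partial\Phi=1$, so we may take $N=1$.

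The valuation of $\Phi(h)$ is $0$ or $1$. For $\lambda=j\alpha^\vee$, the piece $\mathrm{Sp}(\lambda,k)$ is therefore:

- all of $\mathrm{Gr}^\lambda$ if $2j\le k$;
- an affine space of dimension $k$ if $2j=k+1$;
- empty if $2j>k+1$.

The series of Theorem 1.2.4 is $1/\big((1-z)(1-q^2z)\big)$.

### 8.2. Hilbert schemes of plane curve singularities

Let $G=\mathrm{GL}_n$ and $V=\mathfrak{gl}_n\oplus\mathbb C^n$. Let $f\in\mathcal O[x]$ be monic and squarefree, with $f\equiv x^n\bmod t$. Identify $\mathcal O[x]/(f)$ with $\mathcal O^n$. Take $v=(\gamma,w)$, where $\gamma$ is multiplication by $x$ and $w=1$.

This vector is very stable. A covector $(\eta,\zeta)\in\mathfrak{gl}_n\oplus(\mathbb C^n)^*$ that vanishes on $\mathfrak g\cdot v$ satisfies $[\gamma,\eta]+w\zeta=0$. Multiplying by $\gamma^j$ and taking traces gives $\zeta(\gamma^jw)=0$ for all $j$, so $\zeta=0$. Then $\eta$ commutes with $\gamma$, so it is nilpotent only if it is zero.

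By Garner and Kivinen [GK], $\mathrm{Sp}_k$ is the union of the punctual Hilbert schemes of the curve germ $t^{kn}f(x/t^k)=0$. Theorem 6.1.1 shows that the homology groups of all these Hilbert schemes, for all lengths and all $k$, form one finitely generated $\mathcal A$-module.

### 8.3. Irregular elements

Let $V=\mathfrak g$. The dimension of $\mathfrak R^\mu$ exceeds that of $\mathfrak V$ by
$$\sum_{\alpha>0}\min(\alpha(\mu),d).$$
So $\mathcal A_d$ raises homological degree by at most $2d$ times the number of positive roots. If $\mathbf M_\gamma$ is finitely generated, then each $H_*(\mathrm{Sp}_k)$ is bounded above in degree.

If $\gamma$ is not regular semisimple, then $\mathrm{Sp}_{t\gamma}$ is infinite-dimensional [KL, §2]. It then contains projective subvarieties of arbitrarily large dimension, and their classes are nonzero. Thus, for $\gamma\in\mathfrak g(\mathcal O)$, the module $\mathbf M_\gamma$ is finitely generated if and only if $\gamma$ is regular semisimple.
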